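\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Span}{\operatorname{span}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Solitons with Threshold Resonances and Embedded Eigenvalues]
{Asymptotic stability of three-dimensional Schr\"odinger solitons with
threshold resonances and embedded eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic stability in the energy space for standing waves of the
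nonlinear Schr\"odinger equation in $\R^3$, without the customary hypothesis
that the continuous spectrum of the linearized operator is regular. Threshold
resonances, threshold eigenvalues and embedded eigenvalues are all allowed,
and a ground state may have any number of internal modes. No symmetry is
imposed on the data. Apart from nondegeneracy of the standing wave, the only
spectral assumption is a Fermi golden rule.
\end{abstract}

\maketitle

\section{Introduction}

A solitary wave keeps its shape because a nonlinear attraction offsets the
spreading of wave packets. When the wave is disturbed, one expects dispersion
to carry off the excess and leave a nearby solitary wave behind. We study this
expectation for the equation
\begin{equation} \label{eq:NLS}
i\partial_t u+\Delta u+\beta(|u|^2)u=0,\qquad x\in\R^3.
\end{equation}
Here $\beta$ is smooth and real, $\beta(0)=0$, and
$|\beta^{(k)}(s)|\les(1+s)^{2-k}$ for $k\le3$. The cubic, cubic-quintic and
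saturated nonlinearities are included. Solutions are taken in
$C_tH^1_x\cap L^8_{t,\rm loc}L^{12}_x$, where the Cauchy problem is locally well
posed and mass, momentum and energy are conserved~\cite{Ca03}.

Let $e^{i\omega t}\phi$, $\omega>0$, be a standing wave with $\phi\in H^1$ real,
radial and bounded. Then $\phi$ and its derivatives decay exponentially. Put
$L_-=-\Delta+\omega-\beta(\phi^2)$ and $L_+=L_--2\beta'(\phi^2)\phi^2$. We make
the usual nondegeneracy assumptions.
\begin{enumerate}
\item[(A1)] $\ker L_-=\Span\{\phi\}$ and
$\ker L_+=\Span\{\partial_1\phi,\partial_2\phi,\partial_3\phi\}$. Thus $\phi$
lies on a smooth curve of standing waves $\phi_{\omega'}$.
\item[(A2)] $\frac{d}{d\omega'}\|\phi_{\omega'}\|_{L^2}^2\ne0$ at
$\omega'=\omega$.
\end{enumerate}

Replace $u$ by $U=(u,\bar u)$, and call a vector \emph{real} if
$U=\sigma_1\overline U$, where $\sigma_j$ are the Pauli matrices. The equation
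becomes $i\partial_tU=-\sigma_3(\Delta U+g(U))$ with $g(U)=\beta(U_1U_2)U$. Its
linear and quadratic parts at $\Phi_*=(\phi,\phi)$, extended to complex vectors
by linearity, are
\[
H=\sigma_3(-\Delta+\omega)+V,\qquad V=-\sigma_3Dg(\Phi_*),\qquad
N=-\tfrac12\sigma_3D^2g(\Phi_*).
\]
The essential spectrum of $H$ is $(-\infty,-\omega]\cup[\omega,\infty)$.

The standard route to asymptotic stability goes through dispersive estimates
for $e^{-itH}$. Eigenvalues and resonances in the essential spectrum obstruct
it. Goldberg~\cite{Go08} showed that for scalar non-selfadjoint operators a
threshold eigenvalue can be projected away if the generalized eigenfunctions are
integrable. He offered this as a test case for the soliton problem, suggesting
that eigenvalues with enough spatial decay might be admissible anywhere in the
spectrum. Resonances had to be excluded. They lower the local decay rate to
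$t^{-1/2}$~\cite{JeKa79,ErSc06}, which is not square integrable, and no spectral
projection removes them.

We show that the nonlinear problem tolerates all of these states, resonances
included, provided that their nonlinear interactions radiate. Some notation is
needed to say this precisely. Let
$R^\pm(\tau)=(\sigma_3(-\Delta+\omega)-\tau\mp i0)^{-1}$, and define
\[
X_\lambda=\{\xi\in L^\infty:\xi=-R^+(\lambda)V\xi\},\qquad
\Lambda=\{\lambda\in\R\setminus\{0\}:X_\lambda\ne0\}.
\]
For $\lambda\ne\pm\omega$ the space $X_\lambda$ is the eigenspace of $H$. At the
thresholds $\pm\omega$ it contains the resonances as well. The set $\Lambda$ is
finite and symmetric. If $\phi>0$, let $\Lambda_0=\Lambda\cap(-\omega,\omega)$
be the set of internal modes. If $\phi$ changes sign, let
$\Lambda_0=\emptyset$. In both cases put $\Lambda_1=\Lambda\setminus\Lambda_0$.

We write $z=(z_\lambda)_{\lambda\in\Lambda_0}$ and
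$\xi=(\xi_\lambda)_{\lambda\in\Lambda_1}$ for families of elements of the
spaces $X_\lambda$ whose sums $\sum z_\lambda$ and $\sum\xi_\lambda$ are real.
A polynomial in $z$ has \emph{type} $m=(m_\lambda)$ if it is homogeneous of
degree $m_\lambda$ in each $z_\lambda$. The \emph{frequency} of $m$ is
$m\cdot\lambda=\sum m_\lambda\lambda$ and its \emph{weight} is
$\sum m_\lambda|\lambda|$. Call $m$ \emph{minimal} if its weight is at least
$\omega$ but falls below $\omega$ when any one factor is removed. Put
\[
\Theta(z)=\sum_{m\ \rm minimal}\ \prod_\lambda|z_\lambda|^{m_\lambda}.
\]
A finite recursion, given in Section~\ref{sec:profile}, attaches to each minimal
$m$ a polynomial $R_m(z)$ of type $m$ with values in the Schwartz space $\cS$.
The leading forcing term at frequency $\mu$ is
\begin{equation} \label{eq:G}
G_\mu(z,\xi)=\sum_{\substack{m\ \rm minimal\\ m\cdot\lambda=\mu}}R_m(z)
+2\sum_{\lambda+\lambda'=\mu}N(z_\lambda,\xi_{\lambda'})
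+\sum_{\lambda+\lambda'=\mu}N(\xi_\lambda,\xi_{\lambda'}).
\end{equation}
For $\mu>\omega$, $\mu\notin\Lambda$, the power radiated by a source $G\in\cS$
is measured by
\[
\Gamma_\mu(G)=\int_{|k|^2=\mu-\omega}|\hat q_1(k)|^2\,dS(k),\qquad
q=(I+VR^+(\mu))^{-1}G,
\]
where $q_1$ is the first component of $q$. Our last assumption is the Fermi
golden rule.
\begin{enumerate}
\item[(A3)] For all small $z$ and $\xi$,
\[
\sum_{\mu>\omega,\ \mu\notin\Lambda}\Gamma_\mu(G_\mu(z,\xi))\gtrsim
\big(\Theta(z)+|z||\xi|+|\xi|^2\big)^2.
\]
\end{enumerate}
For instance, if $\Lambda=\{\pm\omega\}$ and $X_\omega$ is spanned by one
resonance $\xi$, then (A3) is the single condition
$\Gamma_{2\omega}(N(\xi,\xi))\ne0$.

\begin{theorem} \label{thm:main}
Assume {\rm(A1)--(A3)}. There is $\eps_0>0$ with the following property. Let $u$
be a solution of~\eqref{eq:NLS} on $[0,\infty)$ such that
\[
\eps:=\sup_{t\ge0}\ \inf_{\theta,y}\|u(t)-e^{i\theta}\phi(\cdot-y)\|_{H^1}
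\le\eps_0 .
\]
Then there exist $\omega_+$, $v_+\in\R^3$ and $u_+\in H^1$ with
$|\omega_+-\omega|+|v_+|+\|u_+\|_{H^1}\les\eps$, and $C^1$ functions $\theta(t)$
and $y(t)$, such that
\[
\lim_{t\to\infty}\big\|u(t)-e^{i\theta(t)}
\big(e^{iv_+\cdot x/2}\phi_{\omega_+}\big)(\cdot-y(t))-e^{it\Delta}u_+
\big\|_{H^1}=0 .
\]
Moreover $\dot y\to v_+$ and $\dot\theta\to\omega_++|v_+|^2/4$.
\end{theorem}

The theorem applies to unstable and excited states. If $\phi>0$, $L_+$ has
exactly one negative eigenvalue, and the derivative in (A2) is positive, then
$\phi$ is orbitally stable~\cite{We86,GSS87}: all data close to $\phi$ in $H^1$
give global solutions with small $\eps$. This yields the following.

\begin{corollary} \label{cor:stable}
For such a ground state, {\rm(A1)--(A3)} imply that the conclusion of
Theorem~\ref{thm:main} holds for all initial data in an $H^1$ neighborhood of
$\phi$.
\end{corollary}

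Asymptotic stability for Schr\"odinger solitons goes back to Soffer and
Weinstein~\cite{SoWe90}, Buslaev and Perelman~\cite{BuPe95} and
Cuccagna~\cite{Cu01}. The damping of internal modes by radiation originates
in~\cite{Si93,BuPe95,SoWe99}. Arbitrary internal modes were treated by
Cuccagna~\cite{Cu11,Cu14} and Bambusi~\cite{Ba13}. The most general result for
\eqref{eq:NLS} known to us is that of Cuccagna and Maeda~\cite{CuMa21}. Along
with a Fermi golden rule, it assumes that the thresholds are neither eigenvalues
nor resonances, that there are no embedded eigenvalues, that the internal modes
depend smoothly on the frequency, and that none of them is a sum of others.
Corollary~\ref{cor:stable} makes none of these four assumptions.

Cuccagna~\cite{Cu14} remarks that his method could be adapted to embedded
eigenvalues, and Kim~\cite{Ki26} has recently ruled them out for ground states
of pure powers. Neither addresses the thresholds. Singular thresholds cannot be
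dismissed as nongeneric, because standing waves come in one-parameter families
and a threshold is singular whenever an internal mode is created or absorbed
there. See~\cite{DeSc06,CGNT07} for numerical studies. On the line, the
threshold resonance of the cubic equation has been handled for weighted data
in~\cite{LiLu24,Li25}. We know of no earlier theorem for~\eqref{eq:NLS} that
allows a singular threshold.

As in the three-dimensional works above, the Fermi golden rule is a hypothesis.
We do not verify it for a particular translation invariant nonlinearity. Note
also that a harmonic equal to $\omega$, or to an embedded eigenvalue,
contributes nothing to the left side of (A3). Section~\ref{sec:examples} gives
examples with $x$-dependent nonlinearity where (A3) holds in the presence of a
threshold resonance or an embedded eigenvalue.

The proof uses no estimate for $e^{-itH}$. Its starting point is that
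$t^{-1/2}$ belongs to $L^4(1,\infty)$, and that $L^4$ in time is also the norm
controlled by quadratic radiation damping. In this norm Wiener's lemma shows
that, locally in space, the perturbation is close to a superposition of the
states in $X_\lambda$. Testing the equation against a wave packet then bounds
what these states radiate. Several tools are borrowed. The Wiener algebra
argument comes from~\cite{Go06,Go08,Be11} and the refined profile
from~\cite{CuMa21}. Generalized eigenfunctions are used to extract the Fermi
golden rule in~\cite{KMM17,Ma24}, and the double Duhamel argument follows
Tao~\cite{Ta07}.

Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to a local decay
estimate. Section~\ref{sec:resolvent} collects the linear facts. The profile and
the wave packets are constructed in Sections~\ref{sec:profile}
and~\ref{sec:packets}, and Section~\ref{sec:proof} proves the local decay
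estimate.

\section{Reduction to a Local Decay Estimate} \label{sec:reduction}

We write $\|\cdot\|$ for the $H^1$ norm and $\|\cdot\|_r$ for the $L^r$ norm in
time of a scalar or $H^1$-valued function. The $L^2$ inner product
$\la\cdot,\cdot\ra$ is linear in the first argument, and
$[X,Y]=\la\sigma_3X,Y\ra$. The weight is $\rho=\la x\ra^{-3}$.

Let $A_0=1$ and $A_j=i\sigma_3\partial_j$. For $\gamma=(\theta,y)\in\R^4$, the
operator $T_\gamma=e^{i\sigma_3\gamma\cdot A}$ rotates the phase by $\theta$ and
translates by $y$. The conserved quantities are
$\Pi_k(U)=\frac12\la A_kU,U\ra$ and the energy $E$, with
$\nabla E(U)=-\Delta U-g(U)$. For $p=(\omega'+|v|^2/4,v)$ near
$p_*=(\omega,0)$, let $\Phi_p$ be the real vector with first component
$e^{iv\cdot x/2}\phi_{\omega'}$. It is a critical point of $E+p\cdot\Pi$. By (A2)
the map $p\mapsto\Pi(\Phi_p)$ is a local diffeomorphism. The linearization
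\[
H_p=H_p^0+V_p,\qquad H^0_p=\sigma_3(-\Delta+p\cdot A),\qquad
V_p=-\sigma_3Dg(\Phi_p),
\]
is symmetric with respect to $[\cdot,\cdot]$, and $H_{p_*}=H$.

From now on $u$ is a solution as in Theorem~\ref{thm:main}, with $\eps>0$. The
next statement is proved in Section~\ref{sec:profile}.

\begin{proposition} \label{prop:decomp}
There is a smooth family of real vectors $\Phi(p,z)\in\cS$ with
$\Phi(p,0)=\Phi_p$ such that $U=T_\gamma(\Phi(p,z)+\eta)$, where $\gamma,p,z$ are
$C^1$ in $t$ and $|p-p_*|+|z|+\|\eta\|\les\eps$. Put
\[
w=\rho\eta,\qquad B=\Theta(z)+|z|\|w\|+\|w\|^2 .
\]
Then
\begin{gather}
i\partial_t\eta=(H^0_{\dot\gamma}+V_p)\eta+F, \label{eq:eta}\\
|\dot\gamma-p|+|\dot p|\les|z|^2+B,\qquad
|\dot z_\lambda+i\lambda z_\lambda|\les\eps|z|+B, \label{eq:mod}\\
\|F\|_{W^{1,6/5}}\les B+\eps\|\eta\|_{L^6}^2+\|\eta\|_{L^{12}}^4. \label{eq:F}
\end{gather}
\end{proposition}

The principal technical result is the following.

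\begin{theorem} \label{thm:goal}
On $[0,\infty)$ we have $\|B\|_2\les\eps$ and
$\|\eta\|_{L^4L^6\cap L^8L^{12}}\les\eps^{1/2}$.
\end{theorem}

The propagator of $H^0_{\dot\gamma}$ is
$S(t,s)=T_{\gamma(s)-\gamma(t)}e^{i\sigma_3(t-s)\Delta}$. As $T_\gamma$ preserves
all Lebesgue norms, $S$ obeys the free dispersive bound and the free Strichartz
estimates~\cite{KeTa98}: $L^2$ data and forcing in $L^2L^{6/5}+L^1L^2$ give a
solution in $L^qL^r$ whenever $2/q+3/r=3/2$ and $q\ge2$. Write
$\eta=\eta_1+\eta_2$, where
\begin{align*}
\eta_1(t)&=S(t,0)\eta(0)-i\int_0^tS(t,s)F(s)\,ds,\\
\eta_2(t)&=-i\int_0^tS(t,s)V_{p(s)}\eta(s)\,ds .
\end{align*}

\begin{lemma} \label{lem:duhamel}
On any interval $[0,T]$,
\[
\|\eta_1\|_{L^\infty H^1\cap L^2W^{1,6}\cap L^8L^{12}}\les
\eps+\|F\|_{L^2W^{1,6/5}},\qquad
\|\eta_2\|_{L^4L^6\cap L^8L^{12}}\les\|w\|_4 .
\]
If $\|w\|_4<\infty$ on $[0,\infty)$, then $\|\eta_2(t)\|_{L^6}\to0$.
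\end{lemma}

\begin{proof}
The first bound is the Strichartz estimate, with $W^{1,12/5}\subset L^{12}$. For
the second, extend $w$ by zero and note that
$\|V_p\eta\|_{H^1\cap W^{1,1}}\les\|w\|$. Let $t\in[j,j+1]$. The part of the
integral with $s>j-1$ has norm $\les\int_{j-1}^{j+1}\|w\|$ in
$(L^\infty H^1\cap L^8L^{12})([j,j+1])$. This sequence has $\ell^4$ norm
$\les\|w\|_4$.

Divide the rest according to $2^k\le t-s<2^{k+1}$, $k\ge0$, and put
$a_k(t)^2=2^{-k}\int_{t-2^{k+1}}^t\|w\|^2$. The $k$-th piece is
$O(2^{k/2}a_k)$ in $L^2$ by the Strichartz estimate and $O(2^{-k/2}a_k)$ in
$L^\infty$ by the dispersive bound. Hence it is $O(2^{-k/6}a_k)$ in
$L^6\cap L^{12}$. Young's inequality gives
$\|a_k\|_4+\|a_k\|_\infty\les\|w\|_4$, so the pieces can be summed. The last
claim follows because each $a_k(t)$ tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:goal}]
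We have $w\in L^4H^1$ and $F\in L^2W^{1,6/5}$. Hence
$e^{-i\sigma_3t\Delta}T_\gamma\eta_1$ converges in $H^1$, and
$\|\eta(t)\|_{L^6}\to0$. Also $z\to0$, since $z$ is Lipschitz and a power of
$|z|$ is dominated by $\Theta(z)\in L^2$.

The function $J(t)=e^{-i\sigma_3t\Delta}T_\gamma\eta_2$ is bounded in $H^1$. Its
pairing with a Schwartz function converges by the dispersive bound, so $J(t)$
has a weak limit $J_\infty$. Write $J(t)$ as an integral over $s<t$ and
$J_\infty-J(t)$ as a weakly convergent integral over $s'>t$. Then
\begin{align*}
\|J_\infty-J(t)\|^2&=o(1)-\la J_\infty-J(t),J(t)\ra_{H^1}\\
&\les o(1)+\int_0^t\!\!\int_t^\infty\la s'-s\ra^{-3/2}\|w(s)\|\|w(s')\|\,ds'ds.
\end{align*}
Average over $t\in[\tau,2\tau]$. In the region where $s<\tau/2$ or $s'>4\tau$ we
have $s'-s\sim s'$, and H\"older's inequality bounds the contribution by
$C\|w\|_4\|w\|_{L^4(\tau,\infty)}$. The remaining region contributes at most
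\[
\frac1\tau\iint_{[\tau/2,4\tau]^2}|s-s'|^{-1/2}\|w(s)\|\|w(s')\|
\les\tau^{-1/2}\|w\|_{L^2(\tau/2,4\tau)}^2\les\|w\|_{L^4(\tau/2,\infty)}^2 .
\]
Both tend to zero. Therefore
\[
T_\gamma\eta=e^{i\sigma_3t\Delta}U_++r(t),\qquad\|U_+\|+\|r(t)\|\les\eps,
\]
where $e^{-i\sigma_3t\Delta}r(t)$ tends weakly to zero and $\|r(t_n)\|\to0$ along
some sequence $t_n\to\infty$. We may assume that $p(t_n)\to p_+$.

Since $z\to0$ and $\eta\to0$ in $L^4\cap L^6$, the conserved quantities decouple:
\begin{align*}
\Pi(U)&=\Pi(\Phi_{p(t)})+\Pi(U_+)+\Pi(r(t))+o(1),\\
E(U)&=E(\Phi_{p(t)})+\tfrac12\|\nabla U_+\|_{L^2}^2
+\tfrac12\|\nabla r(t)\|_{L^2}^2+o(1).
\end{align*}
Compare these with their limits along $t_n$. The first identity gives
$|p(t)-p_+|\les\|r(t)\|^2+o(1)$. Adding $p_+$ times the first to the second gives
\[
\tfrac12\la(-\Delta+p_+\cdot A)r,r\ra
=(E+p_+\cdot\Pi)(\Phi_{p_+})-(E+p_+\cdot\Pi)(\Phi_{p(t)})+o(1).
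\]
The left side controls $\|r\|^2$. The right side is $O(|p-p_+|^2)+o(1)$ because
$\Phi_{p_+}$ is a critical point. Thus $\|r\|^2\les\|r\|^4+o(1)$, which forces
$r\to0$ and $p\to p_+$. Free waves tend to zero locally in $H^1$, uniformly in
the position of the center, so $\|w\|\to0$. Then \eqref{eq:mod} gives
$\dot\gamma\to p_+$.
\end{proof}

\section{Resolvent Estimates and Resonances} \label{sec:resolvent}

For $t>0$ define operators on $H^1$ by
\[
K(t;\gamma,p)=i\rho\,T_{-\gamma}e^{i\sigma_3t\Delta}V_p\,\rho^{-1},\qquad
K(t)=K(t;tp_*,p_*),
\]
and put $K(t)=0$ for $t\le0$. With the convention
$\hat f(\tau)=\int e^{i\tau t}f(t)\,dt$, we have
$\hat K(\tau)=\rho R^+(\tau)V\rho^{-1}$.

\begin{proposition} \label{prop:kernel}
For $t>0$ the operator $K(t)$ is compact, norm continuous in $t$, and of norm
$\les\la t\ra^{-3/2}$. If $|\gamma-tp_*|\les\eps t$ and $|p-p_*|\les\eps$, then
\[
\|K(t;\gamma,p)-K(t)\|_{H^1\to H^1}\les
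k_\eps(t):=\min\big(\la t\ra^{-3/2},\,\eps\la t\ra t^{-3/2}\big),
\]
and $\|k_\eps\|_1\les\eps^{1/2}$.
\end{proposition}

\begin{proof}
Unitarity gives a uniform bound. The entries of the integral kernel are
multiples of
$t^{-3/2}\rho(x)e^{\pm i(|x+y-x'|^2/4t-\theta)}v(x')$, with $v\in\cS$ depending
smoothly on $p$. Since $\la x\ra\rho\in L^2$, such a kernel has Hilbert--Schmidt
norm $O(t^{-3/2})$. Changing $(\theta,y)$ by $O(\eps t)$ and $p$ by $O(\eps)$
changes it by $O(\eps\la t\ra t^{-3/2})$. Gradients commute with the propagator
and $|\nabla\rho|\les\rho$, so these $L^2$ bounds also hold on $H^1$.
\end{proof}

\begin{proposition} \label{prop:spectrum}
\begin{enumerate}
\item $I+\hat K(\tau)$ is Fredholm of index zero with kernel $\rho X_\tau$. The
set $\Lambda$ is finite, and $X_{-\lambda}=\sigma_1\overline{X_\lambda}$.
\item The generalized kernel of $H_p$ is
$\Span\{\sigma_3A_k\Phi_p,\partial_{p_k}\Phi_p\}_{k=0}^3$, and $[\cdot,\cdot]$ is
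nondegenerate on it.
\item If $\lambda\in\Lambda_0$ and $0\ne\xi\in X_\lambda$, then
$\lambda[\xi,\xi]>0$. In particular $\lambda$ is semisimple.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) $\hat K(\tau)$ is compact, and it tends to zero as $|\tau|\to\infty$ by the
Riemann--Lebesgue lemma. The kernel and the symmetry are read off from the
definitions. Write $\tau\ge0$ as $\omega+k^2$, with $k$ on the path
$i[0,\sqrt\omega]\cup[0,\infty)$. The diagonal entries of $R^+(\tau)$ have kernels
$e^{ik|x|}/4\pi|x|$ and $-e^{-\sqrt{2\omega+k^2}|x|}/4\pi|x|$. As $V$ decays
exponentially, $e^{-c|x|}R^+Ve^{c|x|}$ is a compact analytic family near the
path for small $c>0$. The analytic Fredholm theorem shows that $\Lambda$ is
finite.

(2) Differentiating the equation for $\Phi_p$ gives $H_p\sigma_3A_k\Phi_p=0$ and
$H_p\partial_{p_k}\Phi_p=-\sigma_3A_k\Phi_p$. The form vanishes on the span of the
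$\sigma_3A_k\Phi_p$, and the matrix
$[\sigma_3A_k\Phi_p,\partial_{p_l}\Phi_p]=\partial_{p_l}\Pi_k(\Phi_p)$ is
invertible. So the form is nondegenerate on the stated space. Its orthogonal
complement is invariant, and by (A1) it contains no null vector of $H$. This
proves the claim at $p_*$. For nearby $p$ the Riesz projection keeps rank eight.

(3) Here $\phi>0$, so $L_-\ge0$. The functions $a=\xi_1+\xi_2$ and
$b=\xi_1-\xi_2$ satisfy $L_+a=\lambda b$ and $L_-b=\lambda a$. Hence
$\lambda[\xi,\xi]=\la L_-b,b\ra$. This can vanish only if $a=0$, and then $b=0$.
If $(H-\lambda)Y=\xi$, symmetry would give $[\xi,\xi]=0$.
\end{proof}

The identification of $X_\lambda$ with the eigenspace for $|\lambda|>\omega$ is
Agmon's argument~\cite{Ag75,ErSc06}. It is not needed in the proof.

For $\lambda\in\{0\}\cup\Lambda_0$, let $P_{\lambda,p}$ be the Riesz projection of
$H_p$ for a small circle around $\lambda$. Let $D_p$ be the sum of their ranges.
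It is an invariant subspace of $\cS$, with a basis $d_j(p)$ smooth in $p$, and
$[\cdot,\cdot]$ is nondegenerate on it. Define
$\ell(f)=([\rho^{-1}f,d_j(p_*)])_j$ for $f\in H^1$.

Fix an even real cutoff $\chi\in C_c^\infty(\R)$ equal to $1$ near zero. Let
$\chi_{\lambda,\delta}$ be the Fourier multiplier in time with symbol
$\chi((\tau-\lambda)/\delta)$. For $\lambda\in\Lambda_1$, let $Q_\lambda$ be the
$H^1$-orthogonal projection onto $\rho X_\lambda$. The next lemma takes the
place of a dispersive estimate for $H$.

\begin{lemma} \label{lem:wiener}
There is a function $\kappa_0(\delta)\to0$ as $\delta\to0$ such that, for
$r\in\{2,4\}$ and $f\in L^r(\R;H^1)$,
\[
\Big\|f-\sum_{\lambda\in\Lambda_1}Q_\lambda\chi_{\lambda,\delta}f\Big\|_r
\le\kappa_0(\delta)\|f\|_r+C_\delta\big(\|f+K*f\|_r+\|\ell(f)\|_r\big).
\]
\end{lemma}

\begin{proof}
Fix $\tau_0\in\R$. The function
$\chi((\tau-\tau_0)/\delta)(\hat K(\tau)-\hat K(\tau_0))$ is the Fourier transform
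of an operator-valued function whose $L^1$ norm is at most
\begin{equation} \label{eq:local}
\int\|K(s)\|_{H^1\to H^1}\,\|\check\chi(\cdot-\delta s)-\check\chi\|_1\,ds .
\end{equation}
This tends to zero with $\delta$. Likewise $(1-\chi(\tau/L))\hat K(\tau)$ is the
transform of a function whose $L^1$ norm tends to zero as $L\to\infty$. Neumann
series therefore represent $(I+\hat K)^{-1}$ as the transform of a finite
operator-valued measure near infinity, and near every
$\tau_0\notin\Sigma:=\{0\}\cup\Lambda$. A partition of unity gives
\[
\Big\|f-\sum_{\lambda\in\Sigma}\chi_{\lambda,\delta}f\Big\|_r
\le C_\delta\|f+K*f\|_r .
\]
Put $Q_\lambda=0$ for $\lambda\in\{0\}\cup\Lambda_0$. For these $\lambda$ the map
$\ell$ is injective on $\rho X_\lambda$. So for every $\lambda\in\Sigma$ the
Fredholm property gives
\[
\|h-Q_\lambda h\|\les\|(I+\hat K(\lambda))h\|+|\ell(h)|,\qquad h\in H^1 .
\]
Apply this to $h=\chi_{\lambda,\delta}f(t)$. By \eqref{eq:local}, the difference
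between $(I+\hat K(\lambda))\chi_{\lambda,\delta}f$ and
$\chi_{\lambda,\delta}(f+K*f)$ has norm $o(1)\|f\|_r$ as $\delta\to0$.
\end{proof}

\section{Construction of the Profile} \label{sec:profile}

We use a version of the refined profile of~\cite{CuMa21} that permits
resonances among the internal modes. If $\Lambda_0=\emptyset$, then $z$ is
absent, $\Phi(p,z)=\Phi_p$, and $\Theta=0$. The letter $z$ also denotes the
function $\sum z_\lambda$.

For $\lambda\in\Lambda_0$ define the matrix $M_{\lambda,p}$ on $X_\lambda$ by
$H_pP_{\lambda,p}=P_{\lambda,p}M_{\lambda,p}$, so that $M_{\lambda,p_*}=\lambda$.
We seek polynomials in $z$, smooth in $p$, of the form
\begin{gather*}
\Phi=\Phi_p+\sum_\lambda P_{\lambda,p}z_\lambda+\sum_m\Phi_m,\qquad
a=\sum_ma_m,\qquad b=\sum_mb_m,\\
c_\lambda=-iM_{\lambda,p}z_\lambda+\sum_mc_{\lambda,m}.
\end{gather*}
The sums run over types $m$ of degree at least two and weight less than
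$\omega$. The vector field $\dot\gamma=p+a$, $\dot p=b$, $\dot z=c$ solves the
equation up to the error
\[
\cR=\sigma_3\big(\nabla E(\Phi)+(p+a)\cdot A\Phi\big)
-i(b\cdot\partial_p+c\cdot\partial_z)\Phi .
\]

\begin{proposition} \label{prop:profile}
These polynomials can be chosen so that $\Phi,a,b,c$ are real for real $z$,
$c_{\lambda,m}=0$ unless $m\cdot\lambda=\lambda$, and in every Schwartz seminorm
\[
\cR=\sum_{m\ \rm minimal}R_m(z)+O\big((|p-p_*|+|z|)\Theta(z)\big).
\]
Here $R_m$ is the Taylor term of $\cR$ of type $m$ at $p=p_*$.
\end{proposition}

\begin{proof}
The terms of $\cR$ of degree zero and one vanish. We remove the other types of
weight less than $\omega$ by induction on the degree. Let
$\mathcal D_p=\sum_\lambda(M_{\lambda,p}z_\lambda)\cdot\partial_{z_\lambda}$. On
polynomials of type $m$, this operator is close to the scalar
$\nu=m\cdot\lambda$, which lies in $(-\omega,\omega)$. The equation for type $m$ is
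\[
(H_p-\mathcal D_p)\Phi_m+a_m\cdot\sigma_3A\Phi_p-ib_m\cdot\partial_p\Phi_p
-i\sum_\lambda P_{\lambda,p}c_{\lambda,m}=W_m,
\]
where $W_m$ is determined by terms of lower degree. If $\nu=0$, choose $a_m,b_m$
to match $P_{0,p}W_m$. If $\nu\in\Lambda_0$, choose $c_{\nu,m}$ to match
$P_{\nu,p}W_m$. Set all other coefficients of type $m$ in $a,b,c$ to zero. What
remains of the equation is solved by
\[
\Phi_m=\frac1{2\pi i}\oint(H_p-\tau)^{-1}(\tau-\mathcal D_p)^{-1}W_m\,d\tau,
\]
taken over a small circle around $\nu$. On this circle $(H_p-\tau)^{-1}$
preserves $\cS$ and is smooth in $p$. The construction respects conjugation, so
the reality conditions hold.

Every remaining type has weight at least $\omega$. Unless it is minimal, it is a
minimal type multiplied by at least one more factor, so its size is
$O(|z|\Theta(z))$. The same bound holds for a Taylor remainder of high enough
degree.
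\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decomp}]
The differential of $(\gamma,p,z)\mapsto T_\gamma\Phi(p,z)$ at $(0,p_*,0)$ is an
isomorphism onto the real vectors of $D_{p_*}$. The implicit function theorem
and continuation in $t$ give the decomposition, with $[\eta,d_j(p)]=0$ for all
$j$. In particular
\begin{equation} \label{eq:ell}
|\ell(w)|\les\eps\|w\| .
\end{equation}
The parameters are $C^1$ because $U\in C^1H^{-1}$. Substitution gives
\eqref{eq:eta} with
\begin{multline*}
F=\cR+(\dot\gamma-p-a)\cdot\sigma_3A\Phi
-i\big((\dot p-b)\cdot\partial_p+(\dot z-c)\cdot\partial_z\big)\Phi\\
-\sigma_3\big(Dg(\Phi)-Dg(\Phi_p)\big)\eta-\sigma_3\cN,
\end{multline*}
where $\cN=g(\Phi+\eta)-g(\Phi)-Dg(\Phi)\eta$. The growth conditions on $\beta$
give the pointwise bounds
\begin{gather*}
|\cN|\les|\Phi||\eta|^2+|\eta|^3+|\eta|^5,\qquad
|\cN-\tfrac12D^2g(\Phi)(\eta,\eta)|\les|\eta|^3+|\eta|^5,\\
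|\nabla\cN|\les(|\Phi||\eta|+|\eta|^2+|\eta|^4)|\nabla\eta|
+|\nabla\Phi|(|\eta|^2+|\eta|^4).
\end{gather*}
Let $n=|\dot\gamma-p-a|+|\dot p-b|+|\dot z-c|$, and differentiate
$[\eta,d_j(p)]=0$. The term $[H_p\eta,d_j(p)]$ vanishes because $D_p$ is
invariant. The other terms containing $\eta$ are
$O((n+|z|)\|w\|+\|w\|^2)$. Nondegeneracy of the form on $D_p$ yields
\begin{equation} \label{eq:n}
n\les B .
\end{equation}
This proves \eqref{eq:mod}. H\"older's and Sobolev's inequalities then give
\eqref{eq:F}.
\end{proof}

The same bounds identify the leading part of the forcing:
\begin{equation} \label{eq:Fexp}
F=\sum_{m\ \rm minimal}R_m(z)+2N(z,\eta)+N(\eta,\eta)+F_1+F_2,
\end{equation}
where $F_1\in D_{p_*}$, $\|F_1\|\les B$, and
$\|F_2\|_{L^{6/5}}\les\eps(B+\|\eta\|_{L^6}^2)$.

We also need to know that the size of the internal modes changes only through
the terms collected in $B$.

\begin{lemma} \label{lem:zeta}
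There is a Lipschitz function $\zeta(t)\sim|z(t)|$ with $|\dot\zeta|\les B$.
\end{lemma}

\begin{proof}
Define $E_0$ by $E_0(\Pi(\Phi_p))=E(\Phi_p)$, and put $\cE=E-E_0(\Pi)$. Both $\cE$
and $\nabla\cE$ vanish at every $\Phi_p$. Since $d\Pi(\Phi_*)z=0$, the Hessian of
$\cE$ at $\Phi_*$ in the direction $z$ is
$[Hz,z]=\sum\lambda[z_\lambda,z_\lambda]$. This is positive by
Proposition~\ref{prop:spectrum}. Hence $\zeta:=\cE(\Phi(p,z))^{1/2}\sim|z|$, and
$\nabla\cE(\Phi)=O(|z|)$. By \eqref{eq:n} and Proposition~\ref{prop:profile},
\[
\partial_t\Phi=-i\sigma_3\big(\nabla E(\Phi)+(p+a)\cdot A\Phi\big)+O(B).
\]
The first term is orthogonal to $\nabla\cE(\Phi)$, because $E$ and the $\Pi_k$
Poisson commute. Therefore $|\partial_t\zeta^2|\les\zeta B$.
\end{proof}

\section{Construction of Wave Packets} \label{sec:packets}

Fix $\mu>\omega$ with $\mu\notin\Lambda$, and fix $h=(h_1,0)$ with
$\hat h_1\in C_c^\infty(\R^3\setminus\{0\})$. Let $R_p^\pm(\tau)$ be the limiting
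resolvents of $H_p^0$. Since $V$ has real entries and $X_\mu=0$, both operators
$I+VR^\pm(\mu)$ are invertible on weighted Sobolev spaces of every sufficiently
high order. For $(\tau,p)$ near $(\mu,p_*)$ define
\[
e^0=(R_p^+-R_p^-)h,\qquad f=-(I+V_pR_p^-)^{-1}V_pe^0,\qquad e=e^0+R_p^-f .
\]
Then $(H_p-\tau)e=0$ and $f=-V_pe$. The explicit resolvent kernel and the rapid
decay of $V_p$ show that $f(\tau,p)$ is a smooth function with values in $\cS$.
Write $e_h=e(\mu,p_*)$. If $G=(I+VR^+(\mu))q$, then
\begin{equation} \label{eq:pairing}
[G,e_h]=[q,e^0]=C_\mu\int_{|k|^2=\mu-\omega}\hat q_1\,\overline{\hat h_1}\,dS,
\qquad C_\mu\ne0 .
\end{equation}
Thus $\Gamma_\mu(G)=0$ if and only if $[G,e_h]=0$ for every such $h$.

We now turn $e_h$ into an approximate solution of finite mass for the time
dependent linear equation. Let $\gamma,p$ be Lipschitz functions on $\R$ with
$|p-p_*|+|\dot\gamma-p|+|\dot p|\les\eps$, and put
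\[
\nu(t)=\sup_{s\ne t}\frac{1}{|t-s|\la t-s\ra}
\Big|\int_s^t\big(|\dot\gamma-p|+|\dot p|\big)\Big|\les\eps .
\]
A star denotes the Hardy--Littlewood maximal function in time, and
$\|\cdot\|_-$ is the norm of $\la x\ra^{10}L^2$.

\begin{proposition} \label{prop:packet}
For every $\alpha\in H^1(\R)$ there is a function $\Psi(t,x)$, with
$\Psi(t)\in H^\infty$, such that
\begin{gather}
\|\Psi\|_{L^\infty L^2\cap L^2L^6}\les\|\alpha\|_2, \label{eq:P1}\\
\big\|\rho^{-1}(H^0_{\dot\gamma}+V_p-i\partial_t)\Psi(t)\big\|_{L^2}
\les\nu(t)\alpha^*(t)\quad\text{for a.e. }t, \label{eq:P2}\\
\big\|\,\|\Psi-\alpha e_h\|_-\big\|_2\les\|\dot\alpha+i\mu\alpha\|_2
+\eps\|\alpha\|_2 . \label{eq:P3}
\end{gather}
\end{proposition}

\begin{proof}
Choose $\psi\in C_c^\infty(\R^3\setminus\{0\})$ equal to $1$ near the sphere
$|k|^2=\mu-\omega$ and on the support of $\hat h_1$. Let $P$ be the spatial
multiplier $\operatorname{diag}(\psi,0)$. The function $e_1=R_p^\pm(I-P)f$ does
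not depend on the sign and is smooth in $(\tau,p)$ with values in $\cS$. We have
\begin{equation} \label{eq:e}
e=R_p^+Ph+R_p^-P(f-h)+e_1 .
\end{equation}
Fix a cutoff $\tilde\chi$ supported near $\mu$ with $\tilde\chi(\mu)=1$. For a
symbol $q(\tau,p)$ put
\[
\Op(q)(t)=\frac1{2\pi}\int e^{-i\tau t}\tilde\chi(\tau)\,q(\tau,p(t))\,
\hat\alpha(\tau)\,d\tau .
\]
If $q$ is smooth with values in $\cS$, each seminorm of $\Op(q)$ is bounded by
$C\la\cdot\ra^{-2}*|\alpha|\les\alpha^*$. The retarded and advanced Duhamel
operators
\[
\mathcal G^+F(t)=i\int_{-\infty}^tS(t,s)F(s)\,ds,\qquad
\mathcal G^-F(t)=-i\int_t^\infty S(t,s)F(s)\,ds
\]
are right inverses of $H^0_{\dot\gamma}-i\partial_t$. Following \eqref{eq:e}, define
\[
\Psi=\mathcal G^+P\Op(h)+\mathcal G^-P\Op(f-h)+\Op(e_1).
\]
The endpoint Strichartz estimate gives \eqref{eq:P1}.

We claim that for each smooth $\cS$-valued symbol $q$,
\begin{equation} \label{eq:freeze}
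\|\mathcal G^\pm P\Op(q)(t)-\Op(R_p^\pm Pq)(t)\|_-\les\nu(t)\alpha^*(t).
\end{equation}
The group velocity is bounded below on the support of $\psi$. If
$\gamma'=(\theta',y')$ and $|y'|\les\eps|t-s|$, nonstationary phase gives
\begin{equation} \label{eq:nonstat}
\|T_{-\gamma'}e^{i\sigma_3(t-s)\Delta}Pq\|_-\les\la t-s\ra^{-10}
\|\la x\ra^{10}q\|_{L^2},
\end{equation}
and the same holds for derivatives in $\gamma'$. In the integral defining
$\mathcal G^\pm P\Op(q)(t)$, replace $\gamma(t)-\gamma(s)$ by $(t-s)p(t)$ and
$p(s)$ by $p(t)$. The result is exactly $\Op(R_p^\pm Pq)(t)$. The two replacements
move the parameters by $O(\la t-s\ra^3\nu(t))$, and
$(\la\cdot\ra^{-2}*|\alpha|)(s)\les\la t-s\ra^2\alpha^*(t)$. So the error is
$\les\nu(t)\alpha^*(t)\int\la t-s\ra^{-5}ds$, which proves the claim.

It follows that $\|\Psi-\Op(e)\|_-\les\nu\alpha^*$. Hence
$V_p\Psi=-\Op(f)+O(\nu\alpha^*)$ in $\rho L^2$. On the other hand,
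$(H_p^0-\tau)e_1=(I-P)f$, so
\[
(H^0_{\dot\gamma}-i\partial_t)\Psi=\Op(f)+(\dot\gamma-p)\cdot\sigma_3A\Op(e_1)
-i\dot p\cdot\Op(\partial_pe_1).
\]
Adding the two identities gives \eqref{eq:P2}.

By \eqref{eq:e} and \eqref{eq:nonstat}, $e$ is $C^3$ in $(\tau,p)$ for the norm
$\|\cdot\|_-$. Replacing $p(t)$ by $p_*$ in $\Op(e)$ therefore costs
$O(\eps\alpha^*)$. Finally
$\|\tilde\chi(\tau)e(\tau,p_*)-e_h\|_-\les|\tau-\mu|$, and Plancherel's theorem
gives \eqref{eq:P3}.
\end{proof}

\section{Proof of the Local Decay Estimate} \label{sec:proof}

Fix $T>0$ and extend all functions from $[0,T]$ to $\R$ as follows. Extend
$\eta,w,F,F_1,F_2$ by zero. Keep $p$ constant outside $[0,T]$, with
$\dot\gamma=p$ there. Let $z$ and $\zeta$ decrease linearly to zero on the end
intervals $[-1,0]$ and $[T,T+1]$. Set $B=\eps$ on these two intervals and $B=0$
beyond them. Then \eqref{eq:mod}, \eqref{eq:ell} and Lemma~\ref{lem:zeta} hold
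almost everywhere on $\R$. Put
\[
\cB=\|B\|_2\ge\eps,\qquad Y=\|\eta\|_{L^4L^6\cap L^8L^{12}} .
\]
These quantities are continuous in $T$. It is therefore enough to show that
\begin{equation} \label{eq:boot}
\cB\le\eps^{1/2}\ \text{ and }\ Y\le\eps^{1/8}\quad\Longrightarrow\quad
\cB\les\eps\ \text{ and }\ Y\les\eps^{1/2},
\end{equation}
with constants independent of $T$.

Assume the left side of \eqref{eq:boot}. By the definition of $B$, we have
$\|w\|_4^2+\|\zeta w\|_2\les\cB$. Lemma~\ref{lem:duhamel} and \eqref{eq:F} give
$Y\les\cB^{1/2}+Y^2$. Hence
\begin{equation} \label{eq:Y}
Y\les\cB^{1/2},\qquad \|\rho\eta_1\|_{L^2H^1\cap L^\infty H^1}\les\cB
\quad\text{on }[0,T].
\end{equation}
It remains to prove $\cB\les\eps$.

We will choose $\delta$ small, and then $\eps_0$ small depending on $\delta$.
Write
\[
\kappa=\delta+\kappa_0(\delta)+C_\delta\eps^{1/4}\le1,
\]
where $C_\delta$ may increase from line to line. Implicit constants do not
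depend on $\delta$.

\begin{lemma} \label{lem:comm}
We have
\[
\Big\|\int\la t-s\ra^{-3/2}|\zeta(t)-\zeta(s)|\,\|w(s)\|\,ds\Big\|_{L^2_t}
\les\eps^{1/2}\cB .
\]
Consequently, if $0\le k(t)\le C_k\la t\ra^{-3/2}$, then
$\|\zeta\,(k*\|w\|)\|_2\les(\|k\|_1+C_k\eps^{1/2})\cB$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:zeta} gives $|\zeta(t)-\zeta(s)|\les\min(\eps,\la t-s\ra B^*(t))$.
The function $\la\tau\ra^{-3/2}\min(\eps,\la\tau\ra B^*(t))$ decreases with
$|\tau|$ and has integral $\les(\eps B^*(t))^{1/2}$. So the inner integral is
$\les(\eps B^*(t))^{1/2}\|w\|^*(t)$. Its $L^2$ norm is
$\les\eps^{1/2}\|B\|_2^{1/2}\|w\|_4$ by the maximal theorem. The second statement
follows from the first and Young's inequality.
\end{proof}

For $\lambda\in\Lambda_1$ define
$\xi_\lambda=\rho^{-1}Q_\lambda\chi_{\lambda,\delta}w$, a function of time with
values in $X_\lambda$. The family $\xi(t)$ is real and $|\xi|\les\eps$. The
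kernel of $\chi_{\lambda,\delta}$ has $L^1$ norm $O(1)$, and that of
$(\partial_t+i\lambda)\chi_{\lambda,\delta}$ has $L^1$ norm $O(\delta)$. By
Lemma~\ref{lem:comm},
\begin{equation} \label{eq:xi}
\begin{gathered}
\|\xi\|_4\les\cB^{1/2},\qquad \|\zeta\xi\|_2\les\cB,\\
\|\dot\xi_\lambda+i\lambda\xi_\lambda\|_4\les\kappa\cB^{1/2},\qquad
\|\zeta(\dot\xi_\lambda+i\lambda\xi_\lambda)\|_2\les\kappa\cB .
\end{gathered}
\end{equation}

\begin{lemma} \label{lem:structure}
The remainder $w'=w-\rho\sum\xi_\lambda$ satisfies
$\|w'\|_4\les\kappa\cB^{1/2}$ and $\|\zeta w'\|_2\les\kappa\cB$.
\end{lemma}

\begin{proof}
On $[0,T]$, Duhamel's formula reads
\[
w(t)+\int_0^tK(t-s;\gamma(t)-\gamma(s),p(s))w(s)\,ds=\rho\eta_1(t).
\]
By Proposition~\ref{prop:kernel}, $\|w+K*w\|\les\|\rho\eta_1\|+k_\eps*\|w\|$
there. The function $w+K*w$ vanishes for $t<0$ and is
$O(\eps\la t-T\ra^{-1/2})$ for $t>T$. The last bound is $O(\eps)$ in $L^4$, and
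$\zeta$ vanishes for $t>T+1$. Using \eqref{eq:ell}, \eqref{eq:Y} and
$\eps\le\cB\le\eps^{1/2}$, we get
\[
\|w+K*w\|_4+\|\ell(w)\|_4\les\cB+\eps^{1/2}\cB^{1/2}\les\eps^{1/4}\cB^{1/2}.
\]
Lemma~\ref{lem:comm} handles both $\zeta\,(k_\eps*\|w\|)$ and the commutator of
$\zeta$ with $K*$. It gives
\[
\|\zeta w+K*(\zeta w)\|_2+\|\ell(\zeta w)\|_2\les\eps^{1/2}\cB .
\]
Apply Lemma~\ref{lem:wiener} to $w$ with $r=4$ and to $\zeta w$ with $r=2$. In the
second case, moving $\zeta$ outside $\chi_{\lambda,\delta}$ costs
$C_\delta\eps^{1/2}\cB$, again by Lemma~\ref{lem:comm}.
\end{proof}

The coefficients of $N$ are Schwartz functions, so
$\|N(X,X')\|_{L^{6/5}}\les\|\rho X\|\|\rho X'\|$. We may therefore replace $\eta$
by $\sum\xi_\lambda$ in \eqref{eq:Fexp}. On all of $\R$ this gives
\begin{equation} \label{eq:Ffinal}
F=\sum_{\mu\in\R}G_\mu(z,\xi)+F_1+F_3,\qquad
\|F_3\|_{L^2L^{6/5}}\les\kappa\cB .
\end{equation}
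The terms $R_m(z)$ on the end intervals are $O(\eps^2)$ and have been absorbed in
$F_3$. The sum is finite, and each $G_\mu$ takes values in a fixed finite
dimensional subspace of $\cS$.

\begin{lemma} \label{lem:slow}
For each $\mu$, the function $G_\mu=G_\mu(z(t),\xi(t))$ satisfies
$\|G_\mu\|_2\les\cB$ and $\|\dot G_\mu+i\mu G_\mu\|_2\les\kappa\cB$.
\end{lemma}

\begin{proof}
The first bound, and the second bound for the terms of \eqref{eq:G} involving
$\xi$, follow from \eqref{eq:mod}, \eqref{eq:xi} and the product rule.

Let $x(t)$ be the vector of all monomials in $z(t)$ of minimal type and
frequency $\mu$. Differentiate one of them along the vector field $c(p_*,z)$.
The linear part of $c$ multiplies it by $-i\mu$. The nonlinear part replaces a
factor $z_\lambda$ by a monomial of frequency $\lambda$ and degree at least two.
This preserves the frequency, raises the degree, and does not lower the weight.
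The resulting terms are either minimal or $O(\eps\Theta(z))$. Together with
\eqref{eq:n}, this shows that
\[
\dot x+i\mu x=\mathcal Lx+x_1,\qquad\|x_1\|_2\les\eps\cB,
\]
where $\mathcal L$ is a constant nilpotent matrix. For $|\tau-\mu|\ge\delta$,
nilpotency gives $|\tau-\mu||\hat x(\tau)|\le C_\delta|\hat x_1(\tau)|$. By
Plancherel's theorem,
$\|\dot x+i\mu x\|_2\les\delta\|x\|_2+C_\delta\eps\cB\les\kappa\cB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:goal}]
Fix $\mu>\omega$ with $\mu\notin\Lambda$, and fix $h$ as in
Section~\ref{sec:packets}. Let $\Psi$ be the wave packet with amplitude
\[
\alpha(t)=[G_\mu(z(t),\xi(t)),e_h].
\]
By Lemma~\ref{lem:slow}, $\|\alpha\|_2\les\cB$ and
$\|\dot\alpha+i\mu\alpha\|_2\les\kappa\cB$. We estimate $\int[F,\Psi]\,dt$ in two
ways.

The operator $H^0_{\dot\gamma}+V_p$ is symmetric for $[\cdot,\cdot]$, so on
$[0,T]$
\[
i\frac d{dt}[\eta,\Psi]=[F,\Psi]
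+[\eta,(H^0_{\dot\gamma}+V_p-i\partial_t)\Psi].
\]
The boundary terms are $O(\eps\cB)$ by \eqref{eq:P1}. From \eqref{eq:mod} and
$\zeta(s)\les\zeta(t)+|t-s|B^*(t)$ we get $\nu\les B^*+\eps\zeta$. Hence
$\|\nu w\|_2\les\eps\cB$, and by \eqref{eq:P2} the integral of the last term is
$O(\eps\cB^2)$. Therefore
\begin{equation} \label{eq:upper}
\Big|\int[F,\Psi]\,dt\Big|\les\eps\cB .
\end{equation}

Now insert \eqref{eq:Ffinal}. The term $F_3$ contributes $O(\kappa\cB^2)$ by
\eqref{eq:P1}. In the other terms, \eqref{eq:P3} lets us replace $\Psi$ by
$\alpha e_h$ with the same error. We have $[F_1,e_h]=0$, because $H-\mu$ is
invertible on $D_{p_*}$ and $(H-\mu)e_h=0$. If $\mu'\ne\mu$ and
$\alpha'=[G_{\mu'},e_h]$, integration by parts and Lemma~\ref{lem:slow} give
\[
i(\mu'-\mu)\int\alpha'\bar\alpha
=\int(\dot\alpha'+i\mu'\alpha')\bar\alpha
+\int\alpha'\,\overline{(\dot\alpha+i\mu\alpha)}=O(\kappa\cB^2).
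\]
So $\int[F,\Psi]\,dt=\|\alpha\|_2^2+O(\kappa\cB^2)$. Comparison with
\eqref{eq:upper} yields
\begin{equation} \label{eq:alpha}
\big\|[G_\mu(z,\xi),e_h]\big\|_2^2\les\eps\cB+\kappa\cB^2 .
\end{equation}

By \eqref{eq:pairing}, there are finitely many $h$ such that
$\Gamma_\mu(G)\les\sum_h|[G,e_h]|^2$ on the finite dimensional space containing
the values of $G_\mu$. Summing \eqref{eq:alpha} and applying (A3), we obtain
\[
\big\|\Theta(z)+|z||\xi|+|\xi|^2\big\|_2^2\les\eps\cB+\kappa\cB^2 .
\]
On $[0,T]$ we have $B\les\Theta(z)+|z||\xi|+|\xi|^2+\zeta\|w'\|+\|w'\|^2$. So
Lemma~\ref{lem:structure} gives
\[
\cB^2\les\eps^2+\eps\cB+\kappa\cB^2 .
\]
Choose $\delta$ and then $\eps_0$ so small that the last term can be absorbed.
Then $\cB\les\eps$, and $Y\les\eps^{1/2}$ by \eqref{eq:Y}. This proves
\eqref{eq:boot} and the theorem.
\end{proof}

\section{Examples} \label{sec:examples}

Allow $\beta=\beta(x,s)$ to be a function in $C_c^\infty(\R^3\times[0,\infty))$.
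Translations are then no longer symmetries, $\phi$ need not be radial, and (A1)
becomes $\ker L_-=\Span\{\phi\}$, $\ker L_+=\{0\}$. The preceding proofs apply
with $A_1,A_2,A_3$ omitted, since the dependence on $x$ only adds terms with
compactly supported coefficients. Thus Theorem~\ref{thm:main} holds with $y=0$
and $v_+=0$. In this class the new cases can be exhibited directly.

\begin{proposition} \label{prop:examples}
There are nonlinearities $\beta(x,s)$ and standing waves satisfying
{\rm(A1)--(A3)} for which
\begin{enumerate}
\item[(a)] $\phi>0$ is orbitally stable and $\pm\omega$ are resonances of $H$; or
\item[(b)] $\phi$ changes sign and $H$ has a pair of embedded eigenvalues.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), choose a real $W\in C_c^\infty$ such that $-\Delta+W$ has exactly one
negative eigenvalue $-\omega$, with eigenfunction $\phi>0$, and a one-dimensional
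space of decaying zero energy solutions, spanned by a resonance $\psi$. Two
distant wells will do, one slightly deeper than the critical depth and the other
tuned to the appearance of the second bound state. Put $\omega_1=0$. For (b),
increase this $W$ slightly in size. Let $\phi$ be the new eigenfunction, with
eigenvalue $-\omega$ near zero, and let $\psi$ be the ground state, with
eigenvalue $-\omega_1<-2\omega$. In both cases $L_-=-\Delta+W+\omega$ satisfies
$L_-\psi=\lambda\psi$ with $\lambda=\omega-\omega_1$.

Take real $f_1,f_2\in C_c^\infty$, and for $s\le\max\phi^2$ let
\[
\beta(x,s)=-W+f_1\,(s-\phi^2)+\tfrac12f_2\,(s-\phi^2)^2 .
\]
Then $\phi$ is a standing wave and $L_+=L_--2f_1\phi^2$. Let $h\in C_c^\infty$ be
real and supported where $\phi\psi\ne0$. For small $t$ put $b=\psi+th$ and
$a=L_-b/\lambda$, and define $f_1$ by
\[
-2f_1\phi^2=\frac{t(\lambda^2-L_-^2)h}{\lambda a}.
\]
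Then $L_+a=\lambda b$, so $\xi=\frac12(a+b,a-b)$ belongs to $X_\lambda$. Outside a
compact set it equals $(\psi,0)$. It is a threshold resonance in case (a) and an
embedded eigenfunction in case (b).

We have
$\la L_+\phi,\phi\ra=\frac t\lambda\int h\,(\lambda^2-L_-^2)(\phi^2/\psi)+O(t^2)$.
In a suitable cone at infinity, $\phi^2/\psi$ behaves like a nonzero multiple of
$|x|^{-1}e^{-(2\sqrt\omega-\sqrt{\omega_1})|x|}$. On it $L_-$ acts to leading
order as multiplication by $\omega-(2\sqrt\omega-\sqrt{\omega_1})^2$, which
differs from $\pm\lambda$. So we can choose $h$ with
$\la L_+\phi,\phi\ra\sim-t$. For small $t>0$, the zero eigenvalue of $L_-$ then
moves to a small negative eigenvalue of $L_+$. It follows that $L_+$ is
invertible and that the derivative in (A2), which equals
$-2\la L_+^{-1}\phi,\phi\ra$, is positive. In case (a) this is the only negative
eigenvalue, so $\phi$ is orbitally stable.

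Consider the regularized Fredholm determinant of the analytic family in
Proposition~\ref{prop:spectrum}. At $t=0$ its zeros on the path are a double zero
at $\tau=0$ and a simple zero at $\tau=|\lambda|$. Both persist for $t>0$. By
Rouch\'e's theorem there are no others, so $\Lambda=\{\pm\lambda\}$ and
$\dim X_\lambda=1$.

Condition (A3) now says that $\Gamma_{2|\lambda|}(N(\xi_+,\xi_+))\ne0$, where
$\xi_+$ spans $X_{|\lambda|}$. Take a generalized eigenfunction $e$ at frequency
$2|\lambda|$ as in Section~\ref{sec:packets}, with nonzero outgoing part, and let
$\tilde e$ be the sum of its two components. The function $f_2$ does not affect
$H$, and it contributes $-\frac12\int f_2\phi^3a^2\,\overline{\tilde e}$ to
$[N(\xi_+,\xi_+),e]$. The product $\phi^3a^2\tilde e$ does not vanish identically
near infinity. Hence (A3) holds for all $f_2$ outside a proper affine subspace.
\end{proof}

\end{document}
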